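\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{\bf Lemma}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}

\begin{document}

\title{Replica symmetry and diverging fluctuations of directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the directed polymer in a Gaussian environment on $\Z^d$ is replica symmetric in every dimension and at every positive temperature. We deduce that throughout the low temperature phase the fluctuations of the free energy diverge and, in time average, the endpoint is localized in a single region of bounded size.
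\end{abstract}

\section{Introduction and Main results}

The directed polymer is the basic example of a finite-dimensional disordered system with a glassy phase, see \cite{Co} for a survey. Let $d\geq1$ and let $\Sigma_n$ be the set of nearest-neighbor paths $\sigma=(\sigma_0,\ldots,\sigma_n)$ in $\Z^d$ with $\sigma_0=0$. The Hamiltonian and the partition function at inverse temperature $\beta>0$ are
$$
H_n(\sigma)=\sum_{s=1}^n\omega(s,\sigma_s),\qquad Z_n=\frac{1}{(2d)^n}\sum_{\sigma\in\Sigma_n}e^{\beta H_n(\sigma)},
$$
where the $\omega(s,z)$ are i.i.d. standard Gaussian. We write $G$ for the Gibbs measure and $\langle\cdot\rangle$ for its average. The symbols $\p$ and $\e$ refer to the joint law of $\omega$ and of paths $\sigma,\sigma^1,\sigma^2$ sampled independently from $G$. By superadditivity, the free energy
$$
p(\beta)=\lim_{n\to\infty}\frac1n\e\log Z_n=\sup_{n\geq1}\frac1n\e\log Z_n
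$$
exists. It is convex and $0\leq p(\beta)\leq\beta^2/2$. There is a finite $\beta_c$ such that $p(\beta)<\beta^2/2$ exactly when $\beta>\beta_c$ \cite{CY}, and $\beta_c=0$ exactly when $d\leq2$ \cite{CV,La}. The order parameter is the law of the overlap
$$
R_{1,2}=\frac1n\sum_{s=1}^n\one(\sigma_s^1=\sigma_s^2).
$$
Gaussian integration by parts gives
\begin{align}\label{slope}
\frac1n\partial_\beta\e\log Z_n=\beta(1-\e R_{1,2}),
\end{align}
so every limit point of $\e R_{1,2}$ lies between
$$
q_-=1-\frac{p'(\beta+)}{\beta}\quad\mbox{and}\quad q_+=1-\frac{p'(\beta-)}{\beta}.
$$

When $\Z^d$ is replaced by a tree, the low temperature phase has one step of replica symmetry breaking \cite{DS}. Several nearly disjoint paths share the Gibbs weight, and $\log Z_n$ has fluctuations of order one. It is an old question whether this picture is valid on $\Z^d$ for large $d$. The variational replica computation of M\'ezard and Parisi \cite{MP} produces it, whereas the scaling theory of Fisher and Huse \cite{FH} is built on a single dominant path and growing fluctuations.

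The rigorous results have not separated the two pictures. Divergence of the fluctuations is known for $d=1$ from the work of Piza \cite{Pi} and of Bates and Chatterjee \cite{BC3}, which followed that of Newman and Piza \cite{NP} on planar first-passage percolation. To our knowledge, it has not been shown for any $d\geq2$ at any temperature. We refer to \cite{ADH} for the parallel problem in first-passage percolation, where the lower bounds available in all dimensions concern other quantities, such as the fluctuation of the whole shape \cite{Na}. Concerning the paths, Chatterjee \cite{Ch}, Bates and Chatterjee \cite{BC2} and Bates \cite{Ba} proved localization theorems. The last two works show that if $p'(\beta)$ exists and is less than $\beta$, then most of the Gibbs mass has positive overlap with one of a bounded number of paths. This also happens on the tree. Our first result rules out the tree picture in every finite dimension.

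\begin{theorem}[Replica symmetry]\label{thmRS}
Let $d\geq1$ and $\beta>0$. There is $C=C(d,\beta)$ such that for all large $n$,
$$
\e\bigl\langle(R_{1,2}-\langle R_{1,2}\rangle)^2\bigr\rangle\leq\frac{C}{(\log\log n)^{1/8}}.
$$
Moreover, the distance from $R_{1,2}$ to $[q_-,q_+]$ tends to zero in probability. In particular, $R_{1,2}\to1-p'(\beta)/\beta$ in probability for all but countably many $\beta$.
\end{theorem}

This should be contrasted with the Sherrington--Kirkpatrick model, whose Parisi measure is supported on a whole interval at low temperature \cite{Lo}. Our second result settles the divergence of the fluctuations.

\begin{theorem}[Diverging fluctuations]\label{thmVar}
Let $d\geq1$ and $\beta>\beta_c$. There is $c=c(d,\beta)>0$ such that for all large $n$,
$$
\Var(\log Z_n)\geq c(\log\log n)^{1/8}.
$$
Moreover, $\p(\log Z_n\in J_n)\to0$ for any deterministic intervals $J_n$ of length $o((\log\log n)^{1/16})$.
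\end{theorem}

The range of $\beta$ is optimal, since $\log Z_n-n\beta^2/2$ has a finite almost sure limit for $\beta\leq\beta_c$ by the work of Junk and Lacoin \cite{JL}.

Next, let $\rho_n(x)=G(\sigma_n=x)$ be the endpoint distribution of the polymer of length $n$, and let $x_n$ be a mode of $\rho_n$. For $\beta>\beta_c$, it has macroscopic atoms at a positive fraction of times \cite{CH,CSY}. The favorite region conjecture asserts that almost all of its mass stays within a bounded distance of $x_n$. This is known for some exactly solvable models with $d=1$ \cite{CN,DZ}. In general dimension, Bates and Chatterjee \cite{BC1} obtained localization in one bounded region along a set of times of positive density, and left full density open. We prove the conjecture in this form.

\begin{theorem}[Favorite region]\label{thmFav}
Let $d\geq1$ and $\beta>\beta_c$. Then
$$
\lim_{r\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\e\rho_n\bigl(\{x:|x-x_n|_1>r\}\bigr)=0.
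$$
\end{theorem}

Some comments on the scope of these theorems are in order. The rate in Theorem \ref{thmVar} is far below the power law of the scaling theory, and we do not decide whether the fluctuation exponent is positive. The argument does not cover zero temperature. We also do not know how to remove the time average from Theorem \ref{thmFav}.

Two properties of the low temperature phase enter the proofs. The first was conjectured in \cite[Chapter 6]{Co}, and is the hypothesis $p'(\beta)<\beta$ mentioned above.

\begin{proposition}\label{propq}
If $\beta>\beta_c$, then $p'(\beta+)<\beta$, that is, $q_->0$.
\end{proposition}

Together with Theorem \ref{thmRS}, this shows that one path, depending on $\omega$, has overlap at least $q_--o(1)$ with asymptotically all of the Gibbs mass. For the second property, let $Z_L(y)$ be the part of $Z_L$ that comes from paths ending at $y$.

\begin{proposition}\label{propm}
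If $\beta>\beta_c$, then for every $m>0$ there are $L\geq1$ and $y\in\Z^d$ with $\e Z_L(y)^m>e^{mLp(\beta)}$.
\end{proposition}

Auffinger and Chen \cite{AC16} showed that the Parisi formula is concave in $\gamma=\beta^2$ and that $\gamma$ is Legendre conjugate to the order parameter, so that properties of the overlap can be read from the curvature of the free energy. We do not know whether $p(\sqrt\gamma)$ is concave. Such concavity would give $q_-\geq1-2p(\beta)/\beta^2$ and hence Proposition \ref{propq}. We derive that proposition from a convexity in the order parameter, analogous to the other half of the Legendre structure. For the main estimate, we let the variable conjugate to the overlap depend on time. If the disorder is strengthened along the sampled path with a time profile $\varphi$, then the slope of the free energy is the overlap tested against $\varphi$, and the curvature is the variance of this quantity. We find profiles of small curvature and compare their effect with the entropy available to a path in $\Z^d$.

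Section 2 recalls the Legendre formula on the tree and extracts an inequality that remains true on the lattice. Section 3 computes derivatives along the path and contains the main estimate, Proposition \ref{propkey}. Section 4 combines it with entropy bounds, and Section 5 completes the proofs. We write $p=p(\beta)$, and $C$ denotes constants that depend only on $d$ and $\beta$.

\section{The Legendre formulation on the tree}

On the $2d$-ary tree, the free energy agrees with that of the Random Energy Model \cite{DS},
$$
p_{\rm tree}(\beta)=\min_{0<m\leq1}\Bigl(\frac{\log2d}{m}+\frac{\beta^2m}{2}\Bigr)-\log2d.
$$
Here $m$ and $\beta^2$ are conjugate variables, as explained in \cite[Section 2]{AC16} following Guerra. The minimizer is the limiting probability that two replicas have negligible overlap. On the lattice, the natural functional of $m$ is $m^{-1}\log\e Z_n^m$, and it is still convex. This convexity is due to Chen \cite{Chen}. It comes from the variational representation that underlies \cite{AC15,AC16}, and we include the short argument.

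Let $\one_\sigma$ be the indicator of $\{(s,\sigma_s):1\leq s\leq n\}$. For a nonempty set $\cA\subset\Sigma_n$, define
$$
W_\cA=\frac1{|\cA|}\sum_{\sigma\in\cA}e^{\beta H_n(\sigma)-n\beta^2/2},\qquad\cD(\cA)=\e W_\cA\log W_\cA.
$$
If $\eta$ is uniform on $\cA$ and independent of $\omega$, then $W_\cA$ is the density of the law of $\omega+\beta\one_\eta$ with respect to that of $\omega$. Thus $\cD(\cA)$ is a relative entropy. Set
$$
\Delta=\frac{\beta^2}{2}-p.
$$

\begin{lemma}\label{lemLeg}
For every nonempty $\cA\subset\Sigma_n$,
$$
\log|\cA|-n(\log2d-\Delta)\leq\cD(\cA).
$$
\end{lemma}

\begin{proof}
The function $F=\log W_\cA$ is convex and Lipschitz in finitely many Gaussian variables. By the Bou\'e--Dupuis formula \cite{BD98}, for $m>0$,
$$
\mathcal P(m):=\frac1m\log\e e^{mF}=\sup_u\e\Bigl[F\Bigl(B_1+m\int_0^1u\,dt\Bigr)-\frac m2\int_0^1|u|^2dt\Bigr],
$$
where $B$ is a standard Brownian motion and $u$ ranges over square integrable progressively measurable processes. Each expression in the supremum is convex in $m$, so $\mathcal P$ is convex. Since $\mathcal P(1)=0$ and $\mathcal P'(1)=\cD(\cA)$, the tangent line at $m=1$ gives
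$$
\e\log W_\cA=\mathcal P(0+)\geq-\cD(\cA).
$$
The lemma follows from $Z_n\geq|\cA|(2d)^{-n}e^{n\beta^2/2}W_\cA$ and $\e\log Z_n\leq np$.
\end{proof}

The following heuristic is not used in the proofs, but it explains them. When replica symmetry is broken as on the tree, the competitors of the polymer are far away. Energy can then be moved from one stretch of the polymer to the next at almost no cost. Such transfers require many candidate paths, while a stretch of length $\ell$ in $\Z^d$ has only polynomially many possible endpoints. This is akin to the cutoff effect of Brunet and Derrida \cite{BD97}. We will move an energy of order $\log\ell$ by spreading the transfer over many scales, in the way familiar from Mermin--Wagner arguments \cite{MS}.

\section{Derivatives along the polymer path}

For Theorem \ref{thmFav}, we need to let the starting point vary. In this section and the next, $\rho$ is a deterministic probability measure supported on $K<\infty$ sites of $\Z^d$, and
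$$
G(\sigma)=\frac{\rho(\sigma_0)e^{\beta H_n(\sigma)}}{(2d)^nZ_n^\rho},
$$
where $Z_n^\rho$ is the normalizing constant. We write $Z_n^x$ when $\rho=\delta_x$. Let $\mu_s(z)=G(\sigma_s=z)$. For a function $f(\omega,\sigma)$, denote by $D_sf$ its partial derivative in the coordinate $\omega(s,\sigma_s)$, with $\sigma$ held fixed. For $\varphi\in\mathbb R^n$, set
$$
S_\varphi=\sum_{s=1}^n\varphi_s\bigl(\omega(s,\sigma_s)-\beta+\beta\mu_s(\sigma_s)\bigr),\qquad
Q_\varphi=\sum_{s=1}^n\varphi_s\one(\sigma_s^1=\sigma_s^2).
$$
The next lemma consists of the usual identities for a score and its Fisher information, applied to the law of $\omega$ given the path.

\begin{lemma}\label{lemIBP}
If $f(\omega,\sigma)$ depends on finitely many coordinates of $\omega$ and is $C^1$ with bounded gradient, then
\begin{align}\label{ibp}
\sum_{s=1}^n\varphi_s\e D_sf=\e fS_\varphi.
\end{align}
Furthermore,
\begin{align}\label{fisher}
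\e S_\varphi^2=\sum_{s=1}^n\varphi_s^2+\beta^2\e\Var(Q_\varphi\,|\,\omega,\sigma^1).
\end{align}
\end{lemma}

\begin{proof}
For a fixed path $\sigma$, we have $D_sG(\sigma)=\beta(1-\mu_s(\sigma_s))G(\sigma)$. Apply Gaussian integration by parts to $\omega(s,\sigma_s)f(\omega,\sigma)G(\sigma)$ and sum over $\sigma$ to get \eqref{ibp}. Next, if $\sigma'$ denotes a sample from $G$, then
$$
D_t\mu_s(\sigma_s)=\beta\bigl(G(\sigma'_s=\sigma_s,\sigma'_t=\sigma_t)-\mu_s(\sigma_s)\mu_t(\sigma_t)\bigr).
$$
Hence \eqref{fisher} is the case $f=S_\varphi$ of \eqref{ibp}.
\end{proof}

Let $\omega_{a,b}$ be the environment at the times $a<s\leq b$. Whenever a length $\ell$ and a time $b$ are given, we use the convention
$$
a=\max(b-\ell,0).
$$
Define the scales $r_k=2^{2^k}$ for $k\geq0$. Our main estimate says that observables of size $\log\ell$, attached to time slabs of length $\ell$, can respond only weakly to the disorder on the path.

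\begin{proposition}\label{propkey}
Let $\kappa\geq1$ be an integer, $A\geq1$ and $w_1,\ldots,w_n\in[0,1]$. For each $\ell\in\{r_1,\ldots,r_\kappa\}$ and $1\leq b\leq n$, let $Y_{\ell,b}$ be a function of $\sigma_a,\sigma_b$ and finitely many coordinates of $\omega_{a,b}$, which is $C^1$ with partial derivatives bounded by $\beta$. Assume that
$$
\frac1n\sum_{b=1}^n\e|Y_{\ell,b}|\leq A\log\ell
\qquad\mbox{and}\qquad
\e D_sY_{\ell,b}\geq\beta w_s\quad\mbox{for $a<s\leq b$}.
$$
Then
$$
\frac1n\sum_{s=1}^nw_s\leq\frac{r_\kappa}{n}+\frac{C\sqrt A}{\kappa^{1/4}}.
$$
\end{proposition}

\begin{proof}
For $1\leq k\leq\kappa$ and $j\in\Z$, let
$$
h_k(j)=\frac1j\quad\mbox{if $r_{k-1}\leq|j|<r_k$},\qquad h_k(j)=0\quad\mbox{otherwise}.
$$
These are disjoint pieces of the kernel of the discrete Hilbert transform. We claim that their Fourier transforms satisfy
\begin{align}\label{fourier}
\sum_{k=1}^\kappa|\hat h_k(\theta)|=2\sum_{k=1}^\kappa\Bigl|\sum_{r_{k-1}\leq j<r_k}\frac{\sin j\theta}{j}\Bigr|\leq2(1+3\pi).
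\end{align}
We may assume $0<\theta\leq\pi$. The terms with $j\leq1/\theta$ contribute at most $1$ to the last sum over $k$. By summation by parts, the sum of $j^{-1}\sin j\theta$ over an interval starting at $j_0$ has absolute value at most $1/(j_0\sin(\theta/2))\leq\pi/(j_0\theta)$. So the rest of the block that straddles $1/\theta$, if there is one, contributes at most $\pi$. The later blocks contribute at most $2\pi$, because their starting points exceed $1/\theta$ and at least double each time. This proves \eqref{fourier}.

Let $S_{k,b}$ and $Q_{k,b}$ correspond to the profile $\varphi_s=h_k(b-s)$. As a function of $b$, $Q_{k,b}$ is the convolution of $h_k$ with a $\{0,1\}$-valued sequence supported on $\{1,\ldots,n\}$. Parseval's identity and \eqref{fourier} give $\sum_{k,b}Q_{k,b}^2\leq Cn$ for every pair of paths. Since $\sum_{k,j}h_k(j)^2\leq2$, it follows from \eqref{fisher} that $\sum_{k,b}\e S_{k,b}^2\leq Cn$. We can therefore fix $k\leq\kappa$ with
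\begin{align}\label{goodscale}
\frac1n\sum_{b=1}^n\e|S_{k,b}|\leq\frac{C}{\sqrt\kappa}.
\end{align}

Set $\ell=r_k$ and $\lambda=\sum_{j>0}h_k(j)$, so that $\lambda\geq\frac12\log\ell$. For $M>0$, choose a smooth $\chi$ with $0\leq\chi'\leq1$, $|\chi|\leq2M\log\ell$ and $\chi(y)=y$ for $|y|\leq M\log\ell$. Then
$$
\e D_s\chi(Y_{\ell,b})\geq\beta w_s-\beta\p(|Y_{\ell,b}|>M\log\ell),\qquad a<s\leq b.
$$
The profile $h_k(b-s)$ is positive only for $s$ in this range. It is negative only for $s>b$, where $D_s\chi(Y_{\ell,b})=0$. Apply \eqref{ibp} to $\chi(Y_{\ell,b})$, sum over $b$ and use Markov's inequality to obtain
$$
\beta\lambda\Bigl(\sum_{s\leq n-\ell}w_s-\frac{nA}{M}\Bigr)\leq\sum_{b=1}^n\e\chi(Y_{\ell,b})S_{k,b}\leq4M\lambda\sum_{b=1}^n\e|S_{k,b}|.
$$
The factor $\lambda$ cancels, and \eqref{goodscale} yields
$$
\frac1n\sum_{s=1}^nw_s\leq\frac\ell n+\frac AM+\frac{CM}{\sqrt\kappa}.
$$
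Take $M=\sqrt A\,\kappa^{1/4}$.
\end{proof}

\section{Some Auxiliary Lemmas}

We use three standard facts about mutual information $I(\cdot\,;\cdot)$. It is bounded by the entropy of either variable. If $X_1,X_2,\ldots$ are independent, then $\sum_iI(X_i;U)\leq I((X_i)_i;U)$. Finally, let $Y$ be the logarithm of the density of a joint law with respect to the product of its marginals. Then $\e Y$ is the mutual information and $\e e^{-Y}\leq1$, so that
\begin{align}\label{infodens}
\e|Y|\leq\e Y+2.
\end{align}

Let $Z_{a,b}(x,y)$ be the partition function of paths from $x$ at time $a$ to $y$ at time $b$ in the environment $\omega_{a,b}$. It has the same law as $Z_{b-a}(y-x)$. Set
$$
I_{a,b}=I\bigl(\omega_{a,b};(\sigma_a,\sigma_b)\bigr),\qquad e_\ell=d\log(2\ell+1).
$$
The first lemma is where the lattice differs from the tree.

\begin{lemma}\label{lemSlab}
Let $1\leq\ell\leq n$.
\begin{itemize}
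\item[$(i)$] We have
$$
\frac1n\sum_{b=1}^nI_{a,b}\leq e_\ell+\frac{\ell\log K}{n}.
$$
\item[$(ii)$] If $\rho=\delta_0$ and $\ell$ is fixed, then as $n\to\infty$, uniformly for bounded $\beta$,
$$
\frac1n\sum_{b=1}^n\e\log Z_{a,b}(\sigma_a,\sigma_b)\geq\frac\ell n\e\log Z_n-e_\ell-o(1).
$$
The terms with $b<\ell$ may be dropped from this sum.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a residue class of $b$ modulo $\ell$, with $j$ elements in $\{1,\ldots,n\}$. The corresponding slabs $(a,b]$ are disjoint and consecutive, so their environments are independent. The positions of $\sigma$ at the ends of these slabs take at most $K(2\ell+1)^{dj}$ values jointly. Hence the sum of $I_{a,b}$ over the class is at most $\log K+je_\ell$. Summing over the classes gives $(i)$.

For $(ii)$, add at most one slab of length less than $\ell$ to obtain a partition $0=t_0<t_1<\cdots<t_{j'}=n$, where $j'\leq j+1$. The Gibbs probability of the sampled positions $(\sigma_{t_i})_i$ is
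$$
\frac1{Z_n}\prod_{i=1}^{j'}Z_{t_{i-1},t_i}(\sigma_{t_{i-1}},\sigma_{t_i}).
$$
The expected logarithm of this probability is the negative of a conditional entropy, so it is at least $-(j+1)e_\ell$. The logarithm of any one factor in the product is bounded in absolute value by $\ell\log2d+\beta\ell\max|\omega(s,z)|$, where the maximum is over $s\leq n$ and $|z|_1\leq n$. This bound has expectation $o(n)$, so the added slab and the terms with $b<\ell$ are negligible. Summing over the classes gives $(ii)$.
\end{proof}

For $a<s\leq b$, let $\mu_s^{a,b}$ be the conditional law of $\sigma_s$ given $\omega$ and $(\sigma_t)_{t\notin(a,b)}$. By the Markov property of $G$, it is a function of $(\omega_{a,b},\sigma_a,\sigma_b)$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $\ell^2(\Z^d)$. Define
$$
\bar R(\sigma)=\frac1n\sum_{s=1}^n\mu_s(\sigma_s),\qquad V_n=\e\Var(R_{1,2}\,|\,\omega,\sigma^1)=\e\bigl(R_{1,2}-\bar R(\sigma^1)\bigr)^2.
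$$

\begin{lemma}\label{lemV}
If $\kappa\geq1$ and $r_\kappa(1+\log K)\leq n$, then
$$
V_n\leq C\bigl(\kappa^{-1/8}+\sqrt{r_\kappa/n}\bigr).
$$
\end{lemma}

\begin{proof}
Let $r=r_\kappa$. Denote by $\hat\mu_s$ the conditional law of $\sigma_s$ given $\omega$ and $(\sigma_t)_{|t-s|\geq r}$, and set
$$
w_s=\e\|\hat\mu_s-\mu_s\|^2=\e\|\hat\mu_s\|^2-\e\|\mu_s\|^2\in[0,1].
$$
For $\ell\in\{r_1,\ldots,r_\kappa\}$ and $1\leq b\leq n$, let
$$
\pi(x,y\,|\,\omega_{a,b})=\e\bigl[G(\sigma_a=x,\sigma_b=y)\,\big|\,\omega_{a,b}\bigr],
$$
and let $\pi(x,y)$ be its expectation. We apply Proposition \ref{propkey} to
$$
Y_{\ell,b}=\log\frac{\pi(\sigma_a,\sigma_b\,|\,\omega_{a,b})}{\pi(\sigma_a,\sigma_b)}.
$$
By \eqref{infodens} and Lemma \ref{lemSlab} $(i)$, the average of $\e|Y_{\ell,b}|$ over $b$ is at most $e_\ell+3$. This is at most $A\log\ell$ for some $A=A(d)$.

For $a<s\leq b$, the derivative of $G(\sigma_a=x,\sigma_b=y)$ in $\omega(s,z)$ equals
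$$
\beta G(\sigma_a=x,\sigma_b=y)\bigl(G(\sigma_s=z\,|\,\sigma_a=x,\sigma_b=y)-\mu_s(z)\bigr).
$$
Let $\mathcal G$ be the $\sigma$-field generated by $(\omega_{a,b},\sigma_a,\sigma_b)$. Averaging over the environment outside the slab and using Bayes' formula, we get
$$
\frac{\partial Y_{\ell,b}}{\partial\omega(s,z)}=\beta\bigl(\mu_s^{a,b}(z)-\e[\mu_s(z)\,|\,\mathcal G]\bigr).
$$
This is $\mathcal G$-measurable and bounded by $\beta$. Since the law of $\sigma_s$ given $\mathcal G$ is $\mu_s^{a,b}$, and $\e[\mu_s^{a,b}\,|\,\omega]=\mu_s$,
$$
\e D_sY_{\ell,b}=\beta\e\bigl(\mu_s^{a,b},\mu_s^{a,b}-\mu_s\bigr)=\beta\bigl(\e\|\mu_s^{a,b}\|^2-\e\|\mu_s\|^2\bigr).
$$
Every $t$ with $|t-s|\geq r$ lies outside $(a,b)$. So $\hat\mu_s$ is a conditional expectation of $\mu_s^{a,b}$, and the last expression is at least $\beta w_s$. Proposition \ref{propkey} now gives
\begin{align}\label{pure}
\frac1n\sum_{s=1}^nw_s\leq\frac rn+C\kappa^{-1/4}.
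\end{align}

It remains to pass to the overlap. For fixed $s,t$, write $g_z=G(\sigma_s=\cdot\,|\,\sigma_t=z)$. Expanding the conditional variance shows that $V_n=n^{-2}\sum_{s,t}\e c_{s,t}$, where
$$
c_{s,t}=\sum_z\mu_t(z)^2(g_z,g_z-\mu_s)\leq\min\Bigl(1,\sum_z\mu_t(z)\|g_z-\mu_s\|\Bigr).
$$
If $|t-s|\geq r$, then $g_{\sigma_t}$ is a conditional expectation of $\hat\mu_s$, so $\e c_{s,t}\leq\sqrt{w_s}$. Thus $V_n\leq2r/n+(n^{-1}\sum_sw_s)^{1/2}$, and \eqref{pure} finishes the proof.
\end{proof}

For the constant profile $\varphi_s=1/n$, we write $S$ in place of $S_\varphi$. Lemma \ref{lemIBP} then reads
\begin{align}\label{constant}
S=\frac{H_n(\sigma)}n-\beta+\beta\bar R(\sigma),\qquad\e S=0,\qquad\e S^2=\frac1n+\beta^2V_n.
\end{align}
This ties the overlap to the energy, and leads to our last lemma.

\begin{lemma}\label{lemR}
Consider any sequence of lengths $n\to\infty$ and initial laws $\rho$ with $\log K=o(n)$. Then $V_n\to0$, and the distances from $R_{1,2}$ and from $\bar R(\sigma)$ to $[q_-,q_+]$ tend to zero in probability.
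\end{lemma}

\begin{proof}
Letting $\kappa\to\infty$ slowly enough in Lemma \ref{lemV} gives $V_n\to0$. By \eqref{constant}, both $R_{1,2}$ and $\bar R(\sigma^1)$ differ from $1-H_n(\sigma^1)/(\beta n)$ by terms that vanish in $L^2$.

At any inverse temperature $\beta'$, each $\log Z_n^x$ is a $\beta'\sqrt n$-Lipschitz function of $\omega$. By Gaussian concentration and a union bound over the $K$ starting points, $n^{-1}\log Z_n^\rho(\beta')\to p(\beta')$ in probability. If $v>p'(\beta+)$, choose $t>0$ with $p(\beta+t)-p(\beta)<tv$. Then
$$
G(H_n\geq nv)\leq e^{-ntv}\frac{Z_n^\rho(\beta+t)}{Z_n^\rho(\beta)}\to0
$$
in probability. The same argument with $t<0$ excludes energies below $nv$ for $v<p'(\beta-)$.
\end{proof}

\section{Proof of Main Results}

We begin with Theorem \ref{thmRS} and Proposition \ref{propq}, which together give Theorem \ref{thmVar}. We then turn to the endpoint. Unless stated otherwise, $\rho=\delta_0$.

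\begin{proof}[\bf Proof of Theorem \ref{thmRS}]
Let $\kappa$ be the largest integer with $r_\kappa\leq\sqrt n$. It is of order $\log\log n$, so Lemma \ref{lemV} gives
\begin{align}\label{rate}
V_n\leq C(\log\log n)^{-1/8}.
\end{align}
By the Efron--Stein inequality for the pair $(\sigma^1,\sigma^2)$, the expected Gibbs variance of $R_{1,2}$ is at most $2V_n$. The remaining assertions follow from Lemma \ref{lemR} and the convexity of $p$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propq}]
Suppose that $\Delta>0$ and $p'(\beta+)\geq\beta$. Take points of differentiability $\beta_i\downarrow\beta$ of $p$, and note that $p'(\beta_i)\geq\beta$. By \eqref{slope} and convexity, we can choose $n_i\to\infty$ such that in the model with parameters $(n,\beta')=(n_i,\beta_i)$,
$$
\e R_{1,2}\to0\qquad\mbox{and}\qquad\frac1n\e\log Z_n\to p.
$$
We will identify the local limit of this sequence and show that it contradicts Lemma \ref{lemLeg}.

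\smallskip
\noindent{\it Step 1: the local limit.} Fix $L\geq1$ and let $t$ be uniform on $\{0,\ldots,n-L\}$, independently of everything else. Define
$$
\eta_s=\sigma_{t+s}-\sigma_t,\qquad\xi(s,z)=\omega(t+s,\sigma_t+z),\qquad1\leq s\leq L,\ |z|_\infty\leq L,
$$
and set $\eta_0=0$. After passing to a subsequence, the law of $\eta$ converges for every $L$ to some law $P_L$ on $\Sigma_L$. These laws are consistent.

Given $\sigma$, the law of $\omega$ has density proportional to $1/Z_n$ with respect to the product Gaussian law with mean $\beta'\one_\sigma$ and unit variances. By the Gaussian logarithmic Sobolev inequality, the relative entropy of the first law with respect to the second, averaged over $\sigma$, is at most
$$
\frac12\e|\nabla\log Z_n|^2=\frac{\beta'^2n}{2}\e R_{1,2}=o(n).
$$
Relative entropy with respect to a product measure is superadditive over disjoint slabs. It is also convex. Hence the average relative entropy of the law of $\xi$ given $\eta$, with respect to the Gaussian law with mean $\beta'\one_\eta$, tends to zero. By Pinsker's inequality, $(\eta,\xi)$ converges in total variation. In the limit, $\eta$ has law $P_L$ and $\xi-\beta\one_\eta$ is an independent standard Gaussian array. We write $E$ for expectation under this limit.

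Before the limit, the law of $\eta$ given $(\xi,\eta_L)$ is proportional to $\exp(\beta'\sum_s\xi(s,\eta_s))$. This property passes to the limit, with $\beta$ in place of $\beta'$. By Bayes' formula, the limiting conditional law is also proportional to $P_L(\eta)\exp(\beta\sum_s\xi(s,\eta_s))$. Therefore $P_L$ is constant on each of the sets
$$
\cA_y=\{\eta\in\Sigma_L:\eta_L=y\}.
$$
In particular, the limiting law of $\xi$ given $\eta_L=y$ has density $W_{\cA_y}$.

\smallskip
\noindent{\it Step 2: the law of the steps.} Lemma \ref{lemSlab} $(i)$, with the convexity and lower semicontinuity of relative entropy, gives
\begin{align}\label{Dsmall}
E\cD(\cA_{\eta_L})\leq e_L.
\end{align}
The same entropy bound keeps the second moments of $\xi$ bounded along the sequence. Since $\log Z_L(y)$ grows at most linearly in the environment, we can also pass to the limit in Lemma \ref{lemSlab} $(ii)$. Using $Z_L(y)=|\cA_y|(2d)^{-L}e^{L\beta^2/2}W_{\cA_y}$, we obtain
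$$
EX+E\cD(\cA_{\eta_L})\geq-e_L,\qquad\mbox{where}\quad X=\log|\cA_{\eta_L}|-L(\log2d-\Delta).
$$
Thus $EX\geq-2e_L$. On the other hand, Lemma \ref{lemLeg} and \eqref{Dsmall} give $EX_+\leq e_L$. So $E|X|\leq4e_L$. Since $P_L(\eta)=P_L(\cA_{\eta_L})/|\cA_{\eta_L}|$ and the entropy of $\eta_L$ is at most $e_L$,
\begin{align}\label{flat}
E\bigl|\log P_L(\eta)+L(\log2d-\Delta)\bigr|\leq5e_L.
\end{align}

Permuting the steps of a path preserves its endpoint, so the steps are exchangeable under every $P_L$. By de Finetti's theorem, there is a random law $u$ on the $2d$ unit vectors such that, given $u$, the steps are i.i.d. with law $u$. The step counts are a sufficient statistic for $u$, so $I(u;\eta)\leq2d\log(L+1)$. Combining this with \eqref{infodens} and \eqref{flat},
$$
E\Bigl|\sum_{s=1}^L\bigl(\log u(\eta_s-\eta_{s-1})+\log2d-\Delta\bigr)\Bigr|=O(\log L).
$$
Given $u$, the summands are i.i.d. and take finitely many values. Unless they vanish almost surely, the conditional $L^1$-norm of their sum is at least of order $\sqrt L$. By Fatou's lemma, they vanish for almost every $u$. Hence there is a set $U$ of unit vectors with
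\begin{align}\label{sizeU}
\log|U|=\log2d-\Delta<\log2d
\end{align}
such that $u$ is uniform on $U$ with some probability $c_0>0$.

Let $\mathcal U_L\subset\Sigma_L$ consist of the paths with all steps in $U$. Then $W_{\mathcal U_L}\leq W/c_0$, where $W=\sum_yP_L(\cA_y)W_{\cA_y}$. We have $\e W=1$, and $\e W\log W\leq e_L$ by \eqref{Dsmall} and convexity. It follows that
\begin{align}\label{DU}
\cD(\mathcal U_L)\leq\e\frac W{c_0}\log_+\frac W{c_0}=O(\log L).
\end{align}

\smallskip
\noindent{\it Step 3: adding a missing direction.} By \eqref{sizeU}, there is a unit vector $v\notin U$. Let $j=\lfloor\sqrt L\rfloor$, and let $\cA\subset\Sigma_{L+j}$ consist of the paths with $j$ steps equal to $v$ and $L$ steps in $U$. We claim that
$$
\cD(\cA)\leq\cD(\mathcal U_L)+\frac{j\beta^2}{2}.
$$
By convexity, it suffices to prove this bound when the times of the $v$-steps are fixed. The other $L$ time layers of $\omega+\beta\one_\eta$ then have density $W_{\mathcal U_L}$, after deterministic translations. Given these layers, the remaining $j$ layers form a mixture of Gaussian laws whose means have squared norm $j\beta^2$. The claim follows from the chain rule for relative entropy.

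Since $|\cA|=\binom{L+j}{j}|U|^L$, Lemma \ref{lemLeg} together with \eqref{sizeU} and \eqref{DU} yields
$$
j\log\frac Lj\leq\log\binom{L+j}{j}\leq j\Bigl(\log2d+\frac{\beta^2}2\Bigr)+O(\log L).
$$
This is false for large $L$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmVar}]
We have $n^{-1}\sum_sD_s\log Z_n=\beta\bar R(\sigma)$. By \eqref{ibp} and \eqref{constant},
$$
\beta\e R_{1,2}=\e(\log Z_n-\e\log Z_n)S\leq\Var(\log Z_n)^{1/2}\Bigl(\frac1n+\beta^2V_n\Bigr)^{1/2}.
$$
Proposition \ref{propq} shows that $\liminf_n\e R_{1,2}\geq q_->0$, so \eqref{rate} gives the variance bound.

For the second assertion, take a smooth nondecreasing $\chi$ with bounded derivative such that $\chi'=1$ on $J_n$ and $|\chi|\leq|J_n|+1$. Applying \eqref{ibp} to $\chi(\log Z_n)$,
$$
\beta\e\bar R(\sigma)\one(\log Z_n\in J_n)\leq(|J_n|+1)\e|S|\to0.
$$
By Lemma \ref{lemR}, $\bar R(\sigma)\geq q_-/2$ with probability tending to one, and the assertion follows.
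\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propm}]
Suppose that for some $m>0$, we have $\e Z_L(y)^m\leq e^{mLp}$ for all $L$ and $y$. This time we apply Proposition \ref{propkey} to
$$
Y_{\ell,b}=\log Z_{a,b}(\sigma_a,\sigma_b)-(b-a)p.
$$
Under the product of the laws of $\omega_{a,b}$ and $(\sigma_a,\sigma_b)$, the expectation of $\exp(m(Y_{\ell,b})_+)$ is at most $2$. The variational formula for relative entropy thus gives
$$
m\e(Y_{\ell,b})_+\leq I_{a,b}+\log2.
$$
Using $|Y|=2Y_+-Y$ and both parts of Lemma \ref{lemSlab}, we get for fixed $\ell$,
$$
\limsup_{n\to\infty}\frac1n\sum_{b=1}^n\e|Y_{\ell,b}|\leq\frac2m(e_\ell+\log2)+e_\ell.
$$
So for any fixed $\kappa$ and all large $n$, the first hypothesis of Proposition \ref{propkey} holds with some $A=A(d,m)$. The partial derivatives of $Y_{\ell,b}$ are $\beta\mu_s^{a,b}(z)$, and
$$
\e D_sY_{\ell,b}=\beta\e\|\mu_s^{a,b}\|^2\geq\beta\e\|\mu_s\|^2.
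$$
We may therefore take $w_s=\e\|\mu_s\|^2$, whose average is $\e R_{1,2}$. Letting $n\to\infty$ gives $q_-\leq C\sqrt A\,\kappa^{-1/4}$ for every $\kappa$, contrary to Proposition \ref{propq}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmFav}]
Given $\omega_{0,n}$, the last $T$ steps of the polymer of length $n+T$ form a polymer with initial law $\rho_n$. In order to use Lemma \ref{lemR}, we first show that for most $n$, only $e^{o(T)}$ sites of $\rho_n$ matter.

\smallskip
\noindent{\it Step 1: few sites matter.} Fix $\delta>0$ and set $\Gamma=\beta^2+2$ and $K=\lfloor e^{\delta T}\rfloor$. Let $\tau(\rho)$ be the mass of $\rho$ outside its $K$ heaviest sites. We claim that
\begin{align}\label{few}
\lim_{T\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\p\bigl(\tau(\rho_n)>e^{-\Gamma T}\bigr)=0.
\end{align}

Put $B=\Gamma+\delta+2$ and $m=\delta/(2B)$, and take $L,y$ from Proposition \ref{propm}. Let $\psi$ be the logarithmic moment generating function of $\log Z_L(y)-Lp$. Since $\psi(m)>0$, the number $v=\psi'(m)$ is positive, and the Cram\'er rate at $v$ is $mv-\psi(m)<mv$. Let $j=\lceil BT/v\rceil$ and $t=jL$, so that $t=O(T)$. By concatenating paths, $\log Z_t$ is bounded below by a sum of $j$ independent copies of $\log Z_L(y)$. Cram\'er's theorem gives, for large $T$,
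$$
\p(\log Z_t\geq tp+BT)\geq e^{-jmv}\geq e^{-\delta T/2-mv}.
$$

For a nonzero finitely supported measure $\nu$, define
$$
\Phi(\nu)=\e\log\sum_x\nu(x)Z_t^x.
$$
This functional is concave and increasing. Any set of $K$ sites contains at least $K/(4t+1)^d$ sites at mutual $\ell^\infty$-distance greater than $2t$, and their partition functions $Z_t^x$ are independent. With probability $1-o(1)$ as $T\to\infty$, one of them is at least $e^{tp+BT}$. The exceptional event contributes at least $-o(T)$ to the expected maximum of $\log Z_t^x$, because $\log Z_t$ has $L^2$-norm $O(T)$. Therefore, uniformly over all uniform laws $\nu$ on $K$ sites,
\begin{align}\label{gain}
\Phi(\nu)\geq tp+BT-\log K-o(T)\geq tp+(\Gamma+2)T-o(T).
\end{align}
A finitely supported probability measure with all weights at most $1/K$ is a convex combination of such uniform laws. By concavity, it also satisfies \eqref{gain}.

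Now suppose that $\tau(\rho)>e^{-\Gamma T}$, and let $\theta$ be the $K$-th largest weight of $\rho$. The measure $\min(\rho,\theta)$ has total mass $K\theta+\tau(\rho)>e^{-\Gamma T}$, and its weights are at most $1/K$ after normalization. Hence
$$
\Phi(\rho)\geq tp+2T-o(T).
$$
For an arbitrary probability measure $\rho$, concavity gives $\Phi(\rho)\geq\e\log Z_t=tp-o(T)$. Consequently, with an error that is uniform in $n$,
$$
\e\log Z_{n+t}-\e\log Z_n=\e\Phi(\rho_n)\geq tp+2T\,\p\bigl(\tau(\rho_n)>e^{-\Gamma T}\bigr)-o(T).
$$
The Ces\`aro averages in $n$ of the left-hand side converge to $tp$. This proves \eqref{few}.

\smallskip
\noindent{\it Step 2: two replicas meet near the end.} Fix $\varepsilon>0$. By Lemma \ref{lemR} and Proposition \ref{propq}, there is $\delta>0$ such that for all large $T$, the polymer of length $T$ satisfies
\begin{align}\label{meet}
\p(R_{1,2}=0)\leq\varepsilon
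\end{align}
for every initial law supported on at most $e^{\delta T}$ sites. Indeed, otherwise we could select a sequence with $\log K=o(T)$ that violates Lemma \ref{lemR}. We use this $\delta$ in Step 1.

Let $\rho$ satisfy $\tau(\rho)\leq e^{-\Gamma T}$, and let $\Lambda$ be a set of $K$ heaviest sites. Jensen's inequality gives $\e(1/Z_T^\rho)\leq e^{\beta^2T/2}$. Since a probability is at most its square root, the Cauchy--Schwarz inequality yields
$$
\e G(\sigma_0\notin\Lambda)\leq\Bigl(\e\sum_{x\notin\Lambda}\rho(x)Z_T^x\Bigr)^{1/2}\Bigl(\e\frac1{Z_T^\rho}\Bigr)^{1/2}\leq\sqrt{\tau(\rho)}\,e^{\beta^2T/2}\leq e^{-T}.
$$
Conditioning $G$ on $\sigma_0\in\Lambda$ produces the polymer with initial law $\rho(\cdot\,|\,\Lambda)$, to which \eqref{meet} applies. So two replicas started from $\rho$ meet with probability at least $1-\varepsilon-2e^{-T}$. When they meet, their endpoints are within distance $2T$. Set
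$$
u_n(r)=\rho_n^{\otimes2}\bigl(|x-x'|_1>r\bigr).
$$
We have shown that
$$
\e u_{n+T}(2T)\leq\varepsilon+2e^{-T}+\p\bigl(\tau(\rho_n)>e^{-\Gamma T}\bigr).
$$
As $\varepsilon$ is arbitrary, \eqref{few} implies
\begin{align}\label{pair}
\lim_{r\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\e u_n(r)=0.
\end{align}

\smallskip
\noindent{\it Step 3: centering at the mode.} For integers $r,r'\geq1$,
$$
\rho_n(x_n)\,\rho_n(|x-x_n|_1>r)\leq u_n(r),\qquad1-u_n(r')\leq(2r'+1)^d\rho_n(x_n).
$$
Considering separately the cases $u_n(r')>1/2$ and $u_n(r')\leq1/2$, we obtain
$$
\rho_n(|x-x_n|_1>r)\leq2u_n(r')+2(2r'+1)^du_n(r).
$$
Take expectations and average over $n\leq N$. By \eqref{pair}, the theorem follows on letting $N$, then $r$, and then $r'$ tend to infinity.
\end{proof}

\end{document}
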